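# Convergence of the operator product expansion at every multi-particle coalescence of Coulomb-Schrödinger wave functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Huang, Jia and Yu derived the leading terms of a two-field operator product expansion (OPE) in the Coulomb-Schrödinger effective field theory, order by order in perturbation theory. We construct the complete OPE for any number of coalescing particles, with arbitrary masses, charges and spectators, and prove nonperturbatively that it converges. The order $r^k$ involves finitely many Wilson coefficients. They depend only on the coalescing particles and contain at most $k/2$ powers of $\ln r$. The series converges out to the nearest additional collision in configuration space. In particular, every atomic eigenfunction equals its Fock series everywhere, which answers a question left open for helium by Morgan in 1986. The OPE extends from eigenstates to all states of bounded energy.

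## I. Introduction

Atoms and molecules are described to good accuracy by the Hamiltonian

$$
H=-\sum_{i=1}^N\frac{\nabla_i^2}{2m_i}+\sum_{i<j}\frac{\alpha\, e_ie_j}{r_{ij}}, \tag{1}
$$

where the second sum may also include pairs formed by a moving particle and a static nucleus. Its eigenfunctions are singular wherever particles meet. These singularities limit the accuracy of basis expansions and guide the choice of trial functions. The aim of this paper is to determine their form to all orders, at every coalescence point.

Two-particle coalescence is well understood. The first-order behavior is due to Löwdin [1] and Kato [2]. Fournais *et al.* [3] proved that near an isolated pair collision $\Psi=\Psi^{(1)}+r_{12}\Psi^{(2)}$, with $\Psi^{(1)}$ and $\Psi^{(2)}$ real analytic.

Logarithms appear when three particles meet. Following Bartlett [4], Fock [5] proposed that helium eigenfunctions are series in $R^n\ln^pR$, where $R$ is the hyperradius. Demkov and Ermolaev [6] extended the formal series to more particles, and Macek [7], Leray [8] and Morgan [9] studied such series rigorously. Morgan constructed, at every energy, infinitely many helium $S$-wave solutions whose Fock series converge for all $R$. He left open whether the physical, decaying eigenfunction is one of them. Flad *et al.* [10] later recorded that a complete proof was still missing, and we know of none since.

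For actual eigenfunctions, the known expansions at multi-particle collisions stop at low order. Hoffmann-Ostenhof, Hoffmann-Ostenhof and Stremnitzer [11] obtained the leading behavior and generalized cusp conditions. Fournais *et al.* [12] proved that $\Psi$ is an explicit factor, containing the first Fock logarithm, times a $C^{1,1}$ function. Later work gives weighted bounds on all derivatives [13] and sharp Fourier regularity after removal of that factor [14], but no expansion to all orders.

Wilson's OPE [15] was applied to cold atoms by Braaten and Platter [16] and to Coulomb systems by Hofmann, Barth and Zwerger [17], who pointed out the lack of convergence results. Such results are known for conformal theories, both relativistic and nonrelativistic [18]. Huang, Jia and Yu [19] established the leading Wilson coefficients of the two-field Coulomb OPE in perturbation theory. They proposed the multi-field OPE as a future problem.

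Here we solve that problem and prove that the resulting series converges. We use the Mellin transform, which is the classical tool for conical singularities [20] and was applied to hydrogen and to pair collisions in helium in Ref. [10]. By itself it yields asymptotic series. Convergence comes from a bound on the Coulomb potential acting on hyperspherical harmonics. Spectators are handled by first expanding in all coordinates at once and then regrouping the terms.

## II. Nonrelativistic Effective Field Theory for Atoms and Molecules

We work in the effective theory of Ref. [19], in which Schrödinger fields $\psi$ and static nuclear fields $\mathcal N$ interact through the instantaneous Coulomb potential. Particle number is conserved. For a state of energy $E$, the amplitude

$$
\Psi(\mathbf r_1,\dots,\mathbf r_N)=\langle0|\psi(\mathbf r_1)\cdots\psi(\mathbf r_N)\,\mathcal N(\mathbf 0)|E\rangle \tag{2}
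$$

obeys $H\Psi=E\Psi$, and the same is true with several species or nuclei. We treat each spin component separately and assume no permutation symmetry.

In the coordinates $X=(\sqrt{2m_i}\,\mathbf r_i)\in\mathbb R^D$ the equation becomes

$$
\Delta\Psi=(U-E)\Psi,\qquad U(X)=\sum_a\frac{g_a}{\operatorname{dist}(X,\Sigma_a)} . \tag{3}
$$

Here $\Sigma_a$ is the plane on which the pair $a=(ij)$ collides, and $g_a=\alpha e_ie_j\sqrt{2\mu_a}$, with $\mu_a$ the reduced mass. We use only that $D\ge3$ and that the $\Sigma_a$ are finitely many affine subspaces of codimension three. A *solution* means a weak solution in $H^1_{\rm loc}$. This includes bound and scattering states.

Place the origin at any coalescence point. Call a plane *active* if it passes through the origin. Let $R_*$ be the distance to the nearest inactive plane, with $R_*=\infty$ if there is none. Write $X=R\Omega$, with $\Omega$ on the unit sphere $S$. For $R<R_*$,

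$$
U-E=\sum_{j\ge1}Q_j,\qquad Q_1=V=\sum_{a\ \rm active}\frac{g_a}{|P_aX|}, \tag{4}
$$

where $P_a$ is the orthogonal projection onto $\Sigma_a^\perp$. For $j\ge2$, $Q_j$ is a homogeneous polynomial of degree $j-2$. The Legendre expansion of the inactive terms gives

$$
\sup_S|Q_j|\le C_\rho\,\rho^{-j}\qquad(j\ge2,\ \rho<R_*). \tag{5}
$$

Let $\Sigma$ be the intersection of the active planes. Split $X=(x,y)$, with $y\in\Sigma$ and $x=r\omega\in\Sigma^\perp\simeq\mathbb R^d$, where $|\omega|=1$ and $d\ge3$. Thus $x$ contains the internal coordinates of the coalescing cluster, or of several clusters coalescing at once. The variable $y$ contains the spectators and any free centers of mass. The potential $V$ depends on $x$ alone.

Let $R_*(y)$ be the distance from $(0,y)$ to the inactive planes, and put $\Sigma^\circ=\{y\in\Sigma:R_*(y)>0\}$.

## III. Multi-particle Operator Product Expansion in Coulomb-Schrödinger EFT

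The first result expands $\Psi$ in the total distance from the coalescence point.

**Theorem 1.** *Let $\Psi$ solve (3) in the ball $R<R_*$. There are unique Lipschitz functions $a_{n,p}$ on $S$ such that*

$$
\Psi(R\Omega)=\sum_{n=0}^\infty\ \sum_{p=0}^{\lfloor n/2\rfloor}a_{n,p}(\Omega)\,R^n\ln^pR\qquad(0<R<R_*) \tag{6}
$$

*and, for every $\rho<R_*$,*

$$
\|a_{n,p}\|_{{\rm Lip}(S)}\le \frac{C_\rho\,\rho^{-n}}{p!}. \tag{7}
$$

*The series converges absolutely and uniformly on every smaller ball.*

The Lipschitz norm includes the supremum norm. No directions are excluded, so (6) also holds where subclusters have already collided.

To state the OPE we first define its Wilson coefficients. Let $\mathcal P_i$ be the homogeneous polynomials of degree $i$ in $x$. Let $\mathcal L_k$ be the space of finite sums $r^k\sum_pf_p(\omega)\ln^pr$ with $f_p\in H^2(S^{d-1})$. Put $\mathcal C_k=0$ for $k<0$, and define recursively

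$$
\mathcal S_k=V\,\mathcal C_{k-1}+\sum_{i\ge0}\mathcal P_i\,\mathcal C_{k-2-i},\qquad
\mathcal C_k=\{u\in\mathcal L_k:\Delta_xu\in\mathcal S_k\}, \tag{8}
$$

where products denote linear spans. For example, $\mathcal C_0$ consists of the constants, and $\mathcal C_1$ is spanned by $\mathcal P_1$ and $\frac12\sum_{a\ \rm active}g_a|P_ax|$.

These spaces are determined by the masses and charges in the cluster. They do not depend on the energy, the state or the spectators.

**Theorem 2.** *Each $\mathcal C_k$ is a finite-dimensional space of continuous functions, of degree at most $\lfloor k/2\rfloor$ in $\ln r$. Fix a basis $C_{k,i}$ of it. For every solution of (3) on $\mathbb R^D$ there are unique real-analytic functions $O_{k,i}$ on $\Sigma^\circ$ that give the expansion of $\Psi$ as $x\to0$. This expansion converges:*

$$
\Psi(x,y)=\sum_{k=0}^\infty\Big[\sum_iC_{k,i}(x)\,O_{k,i}(y)\Big]\qquad\text{for } |x|<R_*(y). \tag{9}
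$$

*For each $y$, the convergence is geometric and uniform on $|x|\le\rho<R_*(y)$. Moreover, near each point $(0,y_0)$ with $y_0\in\Sigma^\circ$,*

$$
\Psi(r\omega,y)=\mathcal F(r,\ r^2\ln r,\ y)(\omega), \tag{10}
$$

*where $\mathcal F$ is holomorphic near $(0,0,y_0)$ and takes values in the continuous functions on $S^{d-1}$.*

Each $O_{k,i}(y)$ is obtained from $\Psi$ by subtracting the more singular terms and letting $x\to0$. This prescription is local, linear and independent of the state. It therefore defines the matrix element of a renormalized composite operator, and (9) is the OPE of the coalescing fields in (2).

## IV. Proof of the Operator Product Expansion

We use two estimates, both proved in Appendix A. Unlabeled norms are those of $L^2(S)$, or of operators on it.

**Lemma 1.** *Let $\Delta\Psi=(U+W)\Psi$ on a bounded open set $\mathcal U$, with $\Psi\in L^2(\mathcal U)$ and $W$ bounded. Both $W$ and the $g_a$ may be complex. Put $J=\frac12\sum_ag_a\operatorname{dist}(X,\Sigma_a)$. For $\mathcal U'\Subset\mathcal U$,*

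$$
\|e^{-J}\Psi\|_{C^1(\mathcal U')}\le C\|\Psi\|_{L^2(\mathcal U)},
$$

*with $C$ uniform for bounded $|g_a|$ and $\|W\|_\infty$. In particular, $\Psi$ is locally Lipschitz.*

**Lemma 2.** *If $Y$ is a spherical harmonic of degree $l$ on $S$, then*

$$
\|VY\|\le\Big(\sum_a|g_a|\Big)\sqrt{2l+D-2}\ \|Y\|. \tag{11}
$$

Hardy's inequality would give a factor of order $l$ in (11). The improvement to $\sqrt l$ is what yields the full radius $R_*$. Summing (11) over $l$ with the Cauchy-Schwarz inequality also shows that $V:H^2(S)\to L^2(S)$ is bounded.

**Step 1: the free propagator.** Let $\Pi_l$ project onto the harmonics of degree $l$, and set

$$
G(z)=\big[z(z+D-2)+\Delta_S\big]^{-1}=\sum_{l\ge0}\frac{\Pi_l}{(z-l)(z+l+D-2)}. \tag{12}
$$

This is a meromorphic family of operators $L^2(S)\to H^2(S)$, with poles only at integers.

Write $\langle z\rangle=1+|z|$ and define

$$
\mathcal Z=\{z:\ \operatorname{Re}z\ge-1,\ \operatorname{dist}(z,\mathbb Z)\ge\tfrac12\}.
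$$

On $\mathcal Z$, the number $z+D-2$ has nonnegative real part and modulus at least $\frac12$. Hence $|z+l+D-2|\ge c(\langle z\rangle+l)$. We also have $|z-l|\ge\langle\operatorname{Im}z\rangle/3$ and $\sum_l|z-l|^{-2}\le C$. Lemma 2 and the Cauchy-Schwarz inequality give

$$
\|VG(z)\|^2\le C\sum_l\frac{2l+D-2}{|z-l|^2(\langle z\rangle+l)^2}\le\frac{C}{\langle z\rangle}.
$$

Estimating the eigenvalues in (12) directly for the other norms, we obtain on $\mathcal Z$

$$
\|G\|+\|VG\|\le C\langle z\rangle^{-1/2},\qquad
\|G\|\le C\langle\operatorname{Im}z\rangle^{-2},\qquad
\|G\|_{L^2\to H^2}\le C\langle z\rangle. \tag{13}
$$

The last bound uses $1+l\le\langle z\rangle+|z-l|$.

**Step 2: the Mellin transform.** Fix $\rho<\rho_1<\rho_2<R_*$. Let $\chi$ be a smooth radial function, equal to $1$ for $R\le\rho$ and to $0$ for $R\ge\rho_1$. Put $u=\chi\Psi$. By Lemma 1, $u$ is Lipschitz. The function

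$$
f=R^2(2\nabla\chi\cdot\nabla\Psi+\Psi\Delta\chi)
$$

is bounded and supported in $\rho\le R\le\rho_1$. For $\operatorname{Re}z<0$ define

$$
\hat u(z)=\int_0^\infty R^{-z-1}u(R\,\cdot)\,dR,\qquad\text{so that}\quad
\sup_S|\hat u(z)|\le\frac{C\rho_1^{-\operatorname{Re}z}}{|\operatorname{Re}z|}. \tag{14}
$$

The corresponding transform $\hat f$ is entire, and $\|\hat f(z)\|\le C\rho^{-\operatorname{Re}z}$ for $\operatorname{Re}z\ge-1$.

The equation for $u$ is

$$
\big[(R\partial_R)^2+(D-2)R\partial_R+\Delta_S\big]u=f+\sum_{j\ge1}R^jQ_j(\Omega)\,u .
$$

Project it onto a spherical harmonic and take the transform. There are no boundary terms, because $u$ and $R\partial_Ru$ are bounded. For noninteger $z$ with $\operatorname{Re}z<0$ we get

$$
\hat u(z)=G(z)B(z),\qquad B(z)=\hat f(z)+\sum_{j\ge1}Q_j\,\hat u(z-j). \tag{15}
$$

The tail of the sum converges locally uniformly in $z$, by (5) with $\rho_2$ and by (14).

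Suppose $\hat u$ is meromorphic with values in $H^2(S)$ for $\operatorname{Re}z<M$. Then (15) continues $B$, and with it $\hat u$, to $\operatorname{Re}z<M+1$. By induction, $\hat u$ is meromorphic on $\mathbb C$, with poles only at $0,1,2,\dots$

We claim that

$$
b(z):=\rho^{\operatorname{Re}z}\|B(z)\|\quad\text{is bounded on }\mathcal Z. \tag{16}
$$

The term $\hat f$ contributes at most a constant to $b(z)$. By (14), the terms with $\operatorname{Re}(z-j)<-1$ contribute at most

$$
C(\rho/\rho_1)^{\operatorname{Re}z}\sum_j(\rho_1/\rho_2)^j\le C.
$$

In each remaining term $z-j\in\mathcal Z$. By (5) and (13), its contribution is at most

$$
\rho^j\|Q_jG(z-j)\|\,b(z-j)\le C(\rho/\rho_2)^j\langle z-j\rangle^{-1/2}\,b(z-j).
$$

Let $b_M$ be the supremum of $b$ on $\mathcal Z\cap\{\operatorname{Re}z<M\}$. Use $\langle z\rangle\le(1+j)\langle z-j\rangle$ and sum over $j$. This gives a constant $C_0$, independent of $M\ge0$, such that

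$$
b_0\le C_0,\qquad b_{M+1}\le\max\Big\{b_M,\ C_0+\frac{C_0\,b_M}{\sqrt{1+M}}\Big\}.
$$

Every $b_M$ is therefore finite. Once $\sqrt{1+M}\ge2C_0$, we have $b_{M+1}\le\max\{b_M,2C_0\}$. This proves (16).

**Step 3: the series.** By (13) and (16),

$$
\|\hat u(z)\|\le C\rho^{-\operatorname{Re}z}\langle\operatorname{Im}z\rangle^{-2}\qquad(z\in\mathcal Z).
$$

We may thus invert the transform along $\operatorname{Re}z=-\frac12$ and move the contour to $\operatorname{Re}z=M+\frac12$. Define

$$
\Psi_n=-\operatorname*{Res}_{z=n}R^z\hat u(z)=R^n\sum_pa_{n,p}(\Omega)\ln^pR ,
$$

where the sum over $p$ is finite. For $R<\rho$ we obtain

$$
\Big\|\Psi(R\,\cdot)-\sum_{n=0}^M\Psi_n(R\,\cdot)\Big\|\le C\,(R/\rho)^{M+1/2}, \tag{17}
$$

with $C$ independent of $M$ and $R$. So the series converges to $\Psi$ in $L^2(S)$. Asymptotic expansions in the functions $R^n\ln^pR$ are unique, so the $a_{n,p}$ do not depend on $\rho$ or $\chi$.

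The circle $|z-n|=\frac12$ lies in $\mathcal Z$, and

$$
a_{n,p}=-\frac1{2\pi i\,p!}\oint_{|z-n|=1/2}(z-n)^p\,\hat u(z)\,dz .
$$

Hence

$$
\|a_{n,p}\|_{H^2(S)}\le C(n+1)\rho^{-n}\,\frac{2^{-p}}{p!}. \tag{18}
$$

Finally, (15) says that $\Delta(R^z\hat u(z))=R^{z-2}B(z)$. Taking residues gives

$$
\Delta\Psi_n=\sum_{j=1}^nQ_j\Psi_{n-j}\qquad\text{on }\mathbb R^D\setminus\{0\}. \tag{19}
$$

**Step 4: uniform convergence.** For $t\in\mathbb C$ put

$$
\Psi_n^t=R^n\sum_pa_{n,p}(\Omega)(\ln R+t)^p .
$$

For real $t$ this equals $e^{-nt}\Psi_n(e^tX)$. By homogeneity of the $Q_j$, the functions $\Psi_n^t$ then satisfy (19). Both sides of (19) are polynomials in $t$, so it holds for complex $t$ as well.

Fix $\rho_0<\rho$ and a closed annulus in $0<R<\rho$ that contains the sphere $R=\rho_0$ in its interior. For $|\lambda|=1$ and $\tau\in\mathbb C$, define

$$
\Xi_{\lambda,\tau}=\sum_n\lambda^n\,\Psi_n^{\tau-\ln\rho_0}.
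$$

By (18), this converges in $H^2$ of the annulus, and its $L^2$ norm there is at most $Ce^{|\tau|/2}$. By (19), it solves

$$
\Delta\Xi=\Big(\lambda V+\sum_{j\ge2}\lambda^jQ_j\Big)\Xi .
$$

Lemma 1 applies uniformly in $\lambda$. Restricting to $R=\rho_0$ gives

$$
\Big\|\sum_{n,p}(\lambda\rho_0)^n\tau^p\,a_{n,p}\Big\|_{{\rm Lip}(S)}\le Ce^{|\tau|/2}.
$$

Apply Cauchy's formula on $|\lambda|=1$ and $|\tau|=\max(p,1)$. The integral converges in $L^2(S)$ and preserves the bound, because Lipschitz balls are closed and convex in $L^2(S)$. With the convention $0^0=1$, Stirling's formula gives

$$
\|a_{n,p}\|_{\rm Lip}\le C\rho_0^{-n}e^{p/2}p^{-p}\le C'\rho_0^{-n}/p!.
$$

Since $\rho_0<R_*$ is arbitrary, (7) follows.

**Step 5: the Wilson coefficients.** For $u=r^k\sum_pf_p\ln^pr$, the equation $\Delta_xu=r^{k-2}\sum_ps_p\ln^pr$ reads

$$
\big[\Delta_\omega+k(k+d-2)\big]f_p+(p+1)(2k+d-2)f_{p+1}+(p+1)(p+2)f_{p+2}=s_p. \tag{20}
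$$

Let finitely many $s_p\in L^2(S^{d-1})$ be given. On the complement of the harmonics of degree $k$, the bracket is an isomorphism $H^2\to L^2$, and (20) determines the $f_p$ in descending order of $p$. On the harmonics of degree $k$ the bracket vanishes. There (20) determines $f_{p+1}$ in descending order, since $2k+d-2>0$, and leaves $f_0$ free. We conclude:

(i) A solution in $\mathcal L_k$ always exists. It is unique up to a homogeneous harmonic polynomial of degree $k$.

(ii) For a nonzero source, its degree in $\ln r$ exceeds that of the source by at most one. There is no increase if the $s_p$ contain no harmonics of degree $k$.

By (i) and induction, each $\mathcal C_k$ is finite dimensional. It contains $\mathcal P_k$, since $\Delta_x\mathcal P_k\subset\mathcal P_{k-2}\mathcal C_0$. Because $d\ge3$ and $\mathcal C_0$ consists of constants, $\mathcal C_k\subset H^2_{\rm loc}(\mathbb R^d)$. The equation in (8) therefore holds across $x=0$.

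Continuity also follows by induction. The source is locally bounded by a multiple of $\sum_a|P_ax|^{-1}$, and uniformly in $x$,

$$
\int_{|x'-x|<\epsilon}|x-x'|^{2-d}\,|P_ax'|^{-1}dx'=O(\epsilon).
$$

The Newton potential of the localized source is thus continuous, and locally it differs from $u$ by a harmonic function.

To count logarithms, note that $V$ is even. Hence $\mathcal C_k=\mathcal C_k^+\oplus\mathcal C_k^-$, where $\mathcal C_k^\pm$ has parity $\pm(-1)^k$ under $x\to-x$, and

$$
\Delta_x\mathcal C_k^\pm\subset V\mathcal C_{k-1}^\mp+\sum_i\mathcal P_i\,\mathcal C^\pm_{k-2-i}.
$$

We claim that the logarithmic degree is at most $k/2$ on $\mathcal C_k^+$ and at most $(k-1)/2$ on $\mathcal C_k^-$. This holds for $k=0,1$, where there are no logarithms and $\mathcal C_0^-=0$. Let $k\ge2$ and assume it below $k$.

- The source for $\mathcal C_k^+$ has degree at most $(k-2)/2$, and (ii) adds at most one.
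- The source for $\mathcal C_k^-$ has degree at most $(k-1)/2$. By parity it contains no harmonics of degree $k$, so (ii) adds nothing.

This proves the first sentence of Theorem 2.

**Step 6: dependence on the spectators.** We show by induction on $n$ that $\Psi_n$ is a polynomial in $y$ of the form

$$
\Psi_n(x,y)=\sum_{k+|\beta|=n}c_{k,\beta}(x)\,y^\beta,\qquad c_{k,\beta}\in\mathcal C_k. \tag{21}
$$

Assume this below $n$. The right side of (19) is then $\sum_{k=0}^n\sigma_k$, where $\sigma_k$ is a homogeneous polynomial of degree $n-k$ in $y$ with coefficients in $\mathcal S_k$. Start from $v_{-2}=v_{-1}=0$ and use (i) to solve successively

$$
\Delta_xv_k=\sigma_k-\Delta_yv_{k-2}\qquad(k=0,\dots,n).
$$

Since $\mathcal C_{k-2}\subset\mathcal S_k$, each $v_k$ can be chosen homogeneous of degree $n-k$ in $y$ with coefficients in $\mathcal C_k$. We have $\Delta_yv_{n-1}=\Delta_yv_n=0$, so $v=\sum_kv_k$ satisfies $\Delta v=\sum_k\sigma_k$.

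Thus $\Psi_n-v$ is harmonic, and hence smooth, on $\mathbb R^D\setminus\{0\}$. It equals $R^n$ times a polynomial in $\ln R$ with coefficients depending on $\Omega$. By (i) in dimension $D$, it is a homogeneous polynomial. Since $\mathcal P_k\subset\mathcal C_k$, this proves (21).

By (21) and Step 5, $\Psi_n^t$ has degree at most $n/2$ in $t$. Therefore $a_{n,p}=0$ for $p>n/2$. The term $\Psi_0$ is constant. For $n\ge1$, (7) bounds the sum of the absolute values of the terms of $\Psi_n$ by

$$
C_\rho\,(R/\rho)^n\max(R,R^{-1}).
$$

This gives absolute and uniform convergence on smaller balls and completes the proof of Theorem 1.

**Step 7: regrouping.** Write $c_{k,\beta}=r^k\sum_{p\le k/2}f_{k,\beta,p}(\omega)\ln^pr$. At $r=1$,

$$
\Psi_n^t(\omega,y)=\sum_{k+|\beta|=n}\sum_pf_{k,\beta,p}(\omega)\,t^p\,y^\beta .
$$

By (7), there is a constant $A$ such that this is at most $CA^n$ in modulus for $|t|\le1$ and $y\in[-1,1]^{D-d}$.

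Bernstein's lemma states that a polynomial of degree at most $n$, bounded by $1$ on $[-1,1]$, is bounded by $(1+\sqrt2)^n$ on the complex unit disc. Apply it to each component of $y$ and then use Cauchy's estimates. With a larger constant $A_1$,

$$
\sup_\omega|f_{k,\beta,p}|\le CA_1^{k+|\beta|}.
$$

Consequently

$$
\mathcal F(r,w,y)=\sum_{k,\beta}\sum_{p\le k/2}f_{k,\beta,p}\,r^{k-2p}w^py^\beta
$$

converges absolutely near the origin. Rearranging (6) gives (10).

The functions $\Phi_k(x,y)=\sum_\beta c_{k,\beta}(x)y^\beta$ are analytic in $y$ near $0$, with values in the finite-dimensional space $\mathcal C_k$. Their coordinates in the basis $C_{k,i}$ define $O_{k,i}(y)$. At $y=0$ we have $\Phi_k(x,0)=\Psi_k(x,0)$, so Theorem 1 gives (9) there for all $|x|<R_*$.

Any point of $\Sigma^\circ$ can serve as the origin, with the same active planes. By uniqueness of the expansion in $r^k\ln^pr$, the functions $O_{k,i}$ obtained from different origins agree on overlaps. This proves Theorem 2. ∎

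For later use, collect the terms of equal degree in $x$ in (19). Let $w_i(x,y)$ be the term of degree $i$ in the Taylor series of $U-V-E$ in $x$. Then

$$
\Delta_x\Phi_k=V\Phi_{k-1}-\Delta_y\Phi_{k-2}+\sum_{i\ge0}w_i\,\Phi_{k-2-i}. \tag{22}
$$

## V. Application of the OPE to Atoms and Molecules

**Fock's expansion.** Consider an atom with a static nucleus, and expand about the point where all electrons sit on the nucleus. Every collision plane is active, so $R_*=\infty$. The same holds at the total collision of any system without static nuclei. Then (7) is valid for every $\rho$, with the following consequence.

**Corollary.** *Every eigenfunction of an $N$-electron atom, of any angular momentum and spin, equals its Fock series (6) on all of $\mathbb R^{3N}$. It is an entire function of the two variables $R$ and $R^2\ln R$, with values in the Lipschitz functions of $\Omega$.*

The case of $S$ states with $N=2$ answers Morgan's question [9].

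**The radius in Theorem 1 is optimal.** Suppose that a point $X_b$ with $|X_b|=R_*$ lies on exactly one inactive plane $\Sigma_b$, and that $g_b\Psi(X_b)\ne0$. Along the ray through $X_b$, the function $J$ equals $\frac12g_b|R-R_*|$ plus a function smooth at $R_*$. By Lemma 1, $\partial_R\Psi$ jumps there by $g_b\Psi(X_b)$.

A series obeying (7) with some $\rho>R_*$ is analytic in $R$ at $R_*$, so it cannot represent $\Psi$ on a larger ball. An example is the positive ground state of $\mathrm H_2^+$ with static nuclei, expanded about one nucleus.

**The first terms for any cluster.** Let $K$ be the lowest order at which $\Phi_K$ does not vanish identically. The Pauli principle forces $K>0$ whenever three or more electrons meet; see also Ref. [11].

For a polynomial $h(x)$, write $\xi=P_ax$ and $\eta=x-\xi$. Define

$$
(T_ah)(\xi,\eta)=\frac{|\xi|}2\int_0^1dt\int_{S^2}\frac{d\mathbf n}{4\pi}\ h\big((1-t)\xi+t|\xi|\mathbf n,\ \eta\big),
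\qquad T=\sum_{a\ \rm active}g_aT_a. \tag{23}
$$

Appendix B shows that $\Delta_xTh=Vh$ for harmonic $h$. Equation (22) and statement (i) then give

$$
\Psi=(1+T)h_K+h_{K+1}+O\big(r^{K+2}|\ln r|\big), \tag{24}
$$

where $h_k$ is a homogeneous harmonic polynomial of degree $k$ in $x$, analytic in $y$. This is a closed form for generalized cusp conditions of the type obtained in Ref. [11].

At the next order the source in (22) has no logarithm. The term $Vh_{K+1}$ has the wrong parity to contain harmonics of degree $K+2$, and $(w_0-\Delta_y)h_K$ is harmonic of degree $K$. By (20), the first logarithm in $\Psi$ is therefore

$$
\frac{r^{K+2}\ln r}{2K+d+2}\ \Pi_{K+2}\big[V\,Th_K\big](\omega), \tag{25}
$$

with the projection taken on $S^{d-1}$. For helium with $K=0$ this is Fock's term, whose known value [5, 12] is

$$
-\frac{\pi-2}{3\pi}\,Z(m\alpha)^2\,\Psi(0)\ \mathbf r_1\cdot\mathbf r_2\,\ln r^2 .
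$$

For a single pair, the mean value property turns (23) into $T_ah=|\xi|h/(2l+2)$ for a harmonic $h$ of degree $l$. The Wilson coefficient is then $[1+\mu_a\alpha e_ie_jr_{ij}/(l+1)]\,h$. The cases $l=0,1$ are the electron-nucleus and electron-electron relations of Ref. [19].

As a multi-particle example, let electrons 1 and 2 with spin up and electron 3 with spin down approach the nucleus. The lowest polynomial allowed by antisymmetry is $\mathbf r_{12}=\mathbf r_1-\mathbf r_2$. By (23), its Wilson coefficient through relative order $r$ is

$$
\begin{aligned}
(1+T)\,\mathbf r_{12}={}&\Big[1-mZ\alpha(r_1+r_2+r_3)+\frac{m\alpha}{4}r_{12}+\frac{m\alpha}2(r_{13}+r_{23})\Big]\mathbf r_{12}\\
&+\frac{mZ\alpha}2\big(r_1\mathbf r_1-r_2\mathbf r_2\big)-\frac{m\alpha}8\big(r_{13}\mathbf r_{13}-r_{23}\mathbf r_{23}\big).
\end{aligned} \tag{26}
$$

## VI. Extension to States of Bounded Energy

An operator identity should hold on a dense set of states. The Hamiltonian (1) has continuous spectrum, so its normalizable eigenstates do not span such a set. The states of bounded energy do.

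**Theorem 3.** *The conclusions of Theorems 1 and 2 hold, with the same Wilson coefficients and the same radii, for every $\Psi\in L^2(\mathbb R^D)$ in a spectral subspace $\{H\le E_{\max}\}$.*

*Proof.* We add one variable, a device familiar from the study of sums of eigenfunctions [21]. By Kato's theorem, $H$ is self-adjoint on $H^2(\mathbb R^D)$ and bounded below. It is therefore bounded on the given subspace, and

$$
\widetilde\Psi(X,s)=\sum_{j\ge0}\frac{s^{2j}}{(2j)!}\,(H^j\Psi)(X)
$$

is an entire function of $s$ with values in $H^2(\mathbb R^D)$. It satisfies $\partial_s^2\widetilde\Psi=H\widetilde\Psi$, that is,

$$
(\Delta_X+\partial_s^2)\widetilde\Psi=U\widetilde\Psi .
$$

For real $s$ this is (3) in dimension $D+1$, with $E=0$ and planes $\Sigma_a\times\mathbb R$. The variable $s$ is one more spectator coordinate, so $V$, $\mathcal C_k$ and $R_*(y)$ are unchanged. Apply Theorems 1 and 2 to $\widetilde\Psi$ and set $s=0$. ∎

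The composite operators are thus defined on a dense domain that is invariant under time evolution, and the OPE converges on that domain.

## VII. Summary and Outlook

We have proved that Coulomb-Schrödinger wave functions have a convergent OPE at every coalescence point, for any number of particles. The Wilson coefficients are generated by the cluster alone through (8). The operator matrix elements are analytic in the remaining coordinates, and order $k$ contains at most $k/2$ logarithms. This extends the leading two-field relations of Ref. [19] and the second-order description of Ref. [12] to convergent series. It also supplies the multi-particle counterpart of the analytic structure found in Ref. [3], and shows that Fock's series represents the physical atomic eigenfunctions.

The result has two limits. First, the values of the $O_{k,i}$ depend on the state and are not all fixed by local analysis. Second, the radius $R_*(y)$ shrinks to zero when an additional collision is approached. Expansions of reduced density matrices, in which the spectators are integrated out, would require estimates that are uniform in that region. We have not proved such estimates.

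## Appendix A: Proofs of the Two Estimates

*Proof of Lemma 1.* This regularity result is standard [2], and we follow the factorization of Ref. [22]. The function $J$ has bounded gradient and satisfies $\Delta J=U$. Hence $\phi=e^{-J}\Psi$ is a weak solution of

$$
\Delta\phi=-2\nabla J\cdot\nabla\phi+(W-\nabla J\cdot\nabla J)\phi ,
$$

an equation with bounded coefficients. Caccioppoli's inequality bounds $\phi$ locally in $W^{1,2}$ by its $L^2$ norm.

If $\phi\in W^{1,q}_{\rm loc}$, then $\Delta\phi\in L^q_{\rm loc}$, and the interior Calderón-Zygmund estimate gives $\phi\in W^{2,q}_{\rm loc}$. Sobolev embedding then raises $q$. After finitely many steps $q>D$, so $\phi\in C^1$. Every constant depends only on the domains and on bounds for the coefficients. ∎

*Proof of Lemma 2.* By the triangle inequality it suffices to treat one projection $P$. Write $X=(\xi,\eta)$ with $\xi=PX\in\mathbb R^3$.

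The function $\phi=R^lY(\Omega)e^{-R^2/2}$ is an eigenfunction of $-\Delta+|X|^2$ with $l$ quanta. Expand it in orthonormal Hermite functions of $\eta$:

$$
\phi=\sum_\nu\phi_\nu(\xi)\,\chi_\nu(\eta).
$$

Each $\phi_\nu$ lies in the single level of the three-dimensional oscillator that has $l-|\nu|$ quanta.

Within one level, each angular momentum $j$ occurs with only one radial quantum number $n$. The matrix of $|\xi|^{-2}$ in that level is therefore diagonal in the angular momentum basis. With $\sigma=j+\frac12$, its entries are

$$
\frac{\int_0^\infty t^{\sigma-1}e^{-t}L_n^\sigma(t)^2\,dt}{\int_0^\infty t^{\sigma}e^{-t}L_n^\sigma(t)^2\,dt}=\frac1\sigma\le2 .
$$

Indeed, the denominator is $\Gamma(n+\sigma+1)/n!$. The Laguerre identity $L_n^\sigma=\sum_{i\le n}L_i^{\sigma-1}$ and orthogonality show that the numerator is

$$
\sum_{i\le n}\frac{\Gamma(i+\sigma)}{i!}=\frac{\Gamma(n+\sigma+1)}{\sigma\,n!}.
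$$

Summing over $\nu$ gives $\int|\phi|^2|\xi|^{-2}dX\le2\int|\phi|^2dX$. In hyperspherical coordinates this reads

$$
\Gamma\big(l+\tfrac D2-1\big)\,\big\|\,|P\Omega|^{-1}Y\big\|^2\le2\,\Gamma\big(l+\tfrac D2\big)\,\|Y\|^2 .
$$

Thus $\||P\Omega|^{-1}Y\|^2\le(2l+D-2)\|Y\|^2$. ∎

## Appendix B: The First-order Wilson Coefficient

Odd powers of $\mathbf n$ average to zero in (23), so $T_ah$ is $|\xi|$ times a polynomial. We prove that, for every polynomial $h$,

$$
\Delta_xT_ah-T_a\Delta_xh=h/|\xi| . \tag{B1}
$$

Since $T_a$ commutes with $\Delta_\eta$, it suffices to check (B1) on the generating function $e^{\mathbf k\cdot\xi}$.

Put $\kappa=|\mathbf k|$. We use the parabolic variables of Coulomb scattering theory [23], $w_\pm=\pm\kappa|\xi|-\mathbf k\cdot\xi$, and the function $\varphi(w)=\int_0^1(e^{tw}-1)\,dt/t$. Then

$$
T_ae^{\mathbf k\cdot\xi}=\int_0^1e^{(1-t)\mathbf k\cdot\xi}\,\frac{\sinh(t\kappa|\xi|)}{2\kappa t}\,dt
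=\frac{e^{\mathbf k\cdot\xi}}{4\kappa}\big[\varphi(w_+)-\varphi(w_-)\big].
$$

Direct differentiation gives

$$
|\nabla w_\pm|^2=-2\mathbf k\cdot\nabla w_\pm=\pm\frac{2\kappa w_\pm}{|\xi|},\qquad
\Delta w_\pm=\pm\frac{2\kappa}{|\xi|},\qquad
w\varphi''+(1-w)\varphi'=1 .
$$

It follows that

$$
(\Delta_\xi-\kappa^2)\big[e^{\mathbf k\cdot\xi}\varphi(w_\pm)\big]=\pm\frac{2\kappa\, e^{\mathbf k\cdot\xi}}{|\xi|},
$$

and hence $(\Delta_\xi-\kappa^2)T_ae^{\mathbf k\cdot\xi}=e^{\mathbf k\cdot\xi}/|\xi|$. Comparing Taylor coefficients in $\mathbf k$ proves (B1). For harmonic $h$, multiplying by $g_a$ and summing over the active planes gives $\Delta_xTh=Vh$.
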